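\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Av}{\mathop{\mathbb{E}}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\boldsymbol{h}}
\newcommand{\bu}{\boldsymbol{u}}

\begin{document}
\title{Roots of Polynomial Congruences to Smooth Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[X]$ be primitive and irreducible, of any degree $n\geq 2$, and let $0<\eta<1/(n+1)$. We prove that the fractions $\nu/m$, where $f(\nu)\equiv 0 \pmod m$ and $m\leq x$ is $x^{\eta}$-smooth, are equidistributed modulo $1$ with discrepancy $O(x^{-\delta})$. The same is true of the vectors $(\nu/m,\ldots,\nu^{n-1}/m)$. For $n\geq 3$, the equidistribution theorems of Hooley and of Kowalski and Soundararajan save only a power of $\log x$. We also obtain a power saving in Hooley's Weyl sums after removing an arbitrarily small proportion of the moduli, and we show that the roots are equidistributed modulo products of two primes.

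The proof rests on a bilinear estimate. We arrange the roots in one-parameter families, on which the Weyl sums become very short exponential sums to a large modulus of unknown factorization. A high moment removes this modulus, and the $q$-van der Corput method handles what is left.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $f\in\Z[X]$ is a fixed primitive irreducible polynomial of degree $n\geq 2$. Let $\mc{R}(m)$ be the set of its roots modulo $m$, and put $\rho(m):=|\mc{R}(m)|$. There are asymptotically $c_fx$ pairs $(m,\nu)$ with $m\leq x$ and $\nu\in\mc{R}(m)$, where $c_f>0$. An old question asks how evenly the fractions $\nu/m$ are spread modulo $1$. More generally, one considers the points
\begin{equation}\label{eq:points}
\left(\frac{\nu}{m},\frac{\nu^2}{m},\ldots,\frac{\nu^{n-1}}{m}\right)\in(\R/\Z)^{n-1},\qquad \nu\in\mc{R}(m).
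\end{equation}
Their Weyl sums are\footnote{We write $e(z):=e^{2\pi iz}$ and $|\h|:=\max_i|h_i|$. In a fraction $\overline{u}/m$, the bar denotes an inverse modulo $m$. The largest and least prime factors of $m$ are $P^+(m)$ and $P^-(m)$, with $P^+(1)=1$ and $P^-(1)=\infty$. The notation $a\mid b^\infty$ means that every prime factor of $a$ divides $b$. Implied constants may always depend on $f$.}
$$
S(\h;m):=\sum_{\nu\in\mc{R}(m)}e\left(\frac{h_1\nu+\cdots+h_{n-1}\nu^{n-1}}{m}\right),\qquad \h\in\Z^{n-1}.
$$

The quadratic case is well understood. Hooley \cite{Hoo63} saved a power of $x$ in $\sum_{m\leq x}S(\h;m)$, and Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth} proved equidistribution to prime moduli. In arbitrary degree, Hooley \cite{Hoo64} showed in 1964 that the fractions $\nu/m$ are equidistributed, but his method saves only a small power of $\log x$. Kowalski and Soundararajan \cite{KS} traced this result to a general property of the Chinese remainder theorem and extended it to the points \eqref{eq:points}, again with a logarithmic saving; see also \cite{Zeh}. It is a long-standing problem to save a power of $x$ in higher degree. Welsh \cite{Wel} has developed a parametrization of the roots with a view to going beyond Hooley's theorem.

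Related sums occur in Chebyshev's problem on large prime factors of polynomial values. Building on \cite{Hoo78}, Heath-Brown \cite{HB01} obtained cancellation for $X^3+2$ over a specially constructed set of roots, for which an auxiliary modulus factors well. His approach has been extended to certain quartics \cite{Dar,dlB,DM} and to all monic cubics \cite{Erm}. Very recently, Chebyshev's problem has been treated in arbitrary degree; see \cite{Exp} and the work of Hu cited there.

Here we obtain a power saving in every degree when the moduli are \emph{$y$-smooth}, that is, when $P^+(m)\leq y$. No average over $\h$ is required.

\begin{thm}\label{thm:smooth}
Let $0<\eta<1/(n+1)$. There is a $\delta=\delta(n,\eta)>0$ such that, uniformly for $2\leq y\leq x^{\eta}$ and $0<|\h|\leq x$,
$$
\sum_{\substack{m\leq x\\ P^+(m)\leq y}}S(\h;m)\ll_{\eta}x^{1-\delta}.
$$
\end{thm}

For $y=x^{\eta}$ these moduli form a positive proportion of all $m\leq x$. The estimate remains non-trivial for much smaller $y$, as the next statement shows. Discrepancy is always taken with respect to boxes.

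\begin{cor}\label{cor:disc}
Let $0<\eta<1/(n+1)$. There are $C,\delta>0$, depending only on $n$ and $\eta$, with the following property. If $(\log x)^C\leq y\leq x^{\eta}$, then the points \eqref{eq:points} with $m\leq x$ and $P^+(m)\leq y$ have discrepancy $O_{\eta}(x^{-\delta})$.
\end{cor}

In fact only a small part of the modulus needs to be smooth. Let $m_z$ denote the largest $z$-smooth divisor of $m$, and set
$$
\mc{M}_{\eta,\kappa}(x):=\{m\leq x: m_{x^{\eta}}>x^{\kappa}\}.
$$

\begin{thm}\label{thm:most}
Let $\eta,\kappa>0$ satisfy $\eta+\kappa<1/(n+1)$. There is a $\delta=\delta(n,\eta,\kappa)>0$ such that, for every multiplicative function $g$ with $|g|\leq 1$ and all $0<|\h|\leq x$,
$$
\sum_{m\in\mc{M}_{\eta,\kappa}(x)}g(m)S(\h;m)\ll_{\eta,\kappa}x^{1-\delta}.
$$
\end{thm}

\begin{rem}
An integer $m\leq x$ outside $\mc{M}_{\eta,\kappa}(x)$ has the form $dm'$ with $d\leq x^\kappa$ and $P^-(m')>x^\eta$. By the upper bound sieve there are $O(\kappa x/\eta)$ of these when $x$ is large. Hence, for every $\e>0$, Hooley's Weyl sums admit a power saving once an explicit set of at most $\e x$ moduli is removed. Taking $g(m)=1/\rho(m)$ when $\rho(m)\geq1$, and $g(m)=0$ otherwise, gives the weighting used in \cite{KS}.
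\end{rem}

Kowalski and Soundararajan also proved equidistribution over moduli with exactly $k$ prime factors. For the roots of a fixed polynomial their result requires $k\to\infty$. We can take $k=2$.

\begin{thm}\label{thm:two}
The points \eqref{eq:points}, with $m=p_1p_2\leq x$ running over products of two distinct primes, become equidistributed as $x\to\infty$. Their discrepancy is $O((\log\log\log x)^n/\log\log x)$.
\end{thm}

\begin{rem}
We do not prove a power saving for the sum over all moduli, and we prove nothing about prime moduli. The method needs a small factor of $m$ over which to average. The exponents $\delta$ are effective but very small, and we have not tried to optimize them.
\end{rem}

\subsection{Proof Strategy}
Take $\h=(1,0,\ldots,0)$ for simplicity. Write $m=ab$, where $a$ is of size $A$ and $b$ is of size $B$, a small power of $A$. We seek cancellation in $b$, on average over $a$ and $\mu\in\mc{R}(a)$.

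A pair $(a,\mu)$ corresponds to an ideal in the field generated by a root of $f$, and hence to a lattice point in an $n$-dimensional box of side $T\asymp A^{1/n}$. We cut this box into parallel lines. Along each line,
$$
a=F(t),\qquad q\mu\equiv R(t)\pmod{F(t)},\qquad |t|\leq T,
$$
where the polynomials $F,R$ and the integer $q$ depend only on the line. Apart from an archimedean factor, reciprocity turns $e(\nu/ab)$ into
\begin{equation}\label{eq:sketch}
e\left(\frac{j(t)\overline{b}}{q}\right)\psi_b(t).
\end{equation}
Here $j(t)$ is an integer, and $\psi_b$ is the exponential of a rational function modulo $b$.

The difficulty is that $q$ is typically of size $T^{n(n-1)/2}$, so the sum over $t$ is very short. If $q$ were smooth we could use the $q$-van der Corput method of Heath-Brown \cite{HB78} and Graham and Ringrose \cite{GR}. This is the route taken in \cite{HB01}. For large $n$, however, $q$ is a value of a form of high degree in few variables, and we cannot arrange for it to be smooth.

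We use instead the fact that, as $b$ varies, the first factor in \eqref{eq:sketch} stays in a group of at most $q$ functions of $t$. Raise the sum over $b$ to the $k$-th power, where $B^k$ is much larger than $q$. Sort the tuples $(b_1,\ldots,b_k)$ by the value of $\overline{b_1}+\cdots+\overline{b_k}$ modulo $q$, and apply Cauchy's inequality. The factor of modulus $q$ cancels exactly, leaving
$$
\sum_{|t|\leq T}\psi_{b_1}(t)\cdots\psi_{b_k}(t)\overline{\psi_{b_{k+1}}(t)\cdots\psi_{b_{2k}}(t)}.
$$
The new modulus $b_1\cdots b_{2k}$ is even larger than $q$, but it is a product of small factors. The $q$-van der Corput method therefore saves a power of $T$, except for a set of tuples of density far below $1/q$. Because this set is so sparse, we need no information about the distribution of $\overline{b_1}+\cdots+\overline{b_k}$.

Several ingredients have earlier sources. The parametrization by lines goes back to Hooley \cite{Hoo78} in the cubic case. Taking a high moment and collecting sums of reciprocals is familiar from Karatsuba's work on short Kloosterman sums \cite{Kar}. A parametrization of roots, repeated differencing and Weil's bound are also combined in \cite{Exp}, for Chebyshev's problem. We have seen only extracts of that preprint and have not seen Hu's work, so their exponential sum estimates may overlap with Proposition~\ref{prop:line}. No result from either is used here.

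\section{Reduction to the Key Estimate}\label{sec:setup}

We use the following standard facts. The function $\rho$ is multiplicative, $\rho(p)\leq n$, and $\rho(p^v)\ll 1$ uniformly in $p$ and $v$ (see \cite{Nag}). In particular $\rho(m)\ll_\e m^\e$. Moreover,
\begin{equation}\label{eq:rho}
\sum_{m\leq x}\rho(m)\ll x,\qquad \sum_{p\leq x}\rho(p)\sim\frac{x}{\log x},
\end{equation}
the second estimate being a form of the prime ideal theorem. We write $G(X):=h_1X+\cdots+h_{n-1}X^{n-1}$.

All of our results follow from a bilinear estimate.

\begin{thm}\label{thm:bilinear}
Let $0<\theta<1/n$. There is a $\delta=\delta(n,\theta)\in(0,1)$ with the following property. Let $\kappa>0$, $A\geq 3$, $1\leq B\leq A^\theta$ and $0<|\h|\leq A^2$, and let $\gamma_b$ be complex numbers with $|\gamma_b|\leq 1$. Assume that either
\begin{itemize}
\item[(i)] $B\geq A^\kappa$, or
\item[(ii)] $B\geq(\log A)^4$ and $\gamma_b$ is supported on primes.
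\end{itemize}
Then
$$
\sum_{a\leq A}\Bigg|\sum_{\substack{b\leq B\\ (a,b)=1}}\gamma_bS(\h;ab)\Bigg|\ll_{\theta,\kappa}AB^{1-\delta}.
$$
\end{thm}

\subsection{Arranging the roots in families}
Call $(F,R,q)$ an \emph{admissible triple} if $q$ is a positive integer and $F,R\in\Z[X]$ satisfy $\deg F=n$ and $1\leq\deg R<n$. Its \emph{height} is the maximum of $q$ and the absolute values of the coefficients of $F$ and $R$.

\begin{lem}\label{lem:lines}
There are positive integers $C,D$, depending only on $f$, such that the following holds. Let $Y$ be large, put $T:=CY^{1/n}$, and let $0<|\h|\leq T^{4n}$. The pairs $(a,\mu)$ with $a\leq Y$, $(a,D)=1$ and $\mu\in\mc{R}(a)$ can be partitioned into an exceptional set of size $O(T^{n-1})$ and $O(T^{n-1})$ families. Each family has the form $\{(a_t,\mu_t):t\in\mc{T}\}$ with $\mc{T}\subseteq\Z\cap[-T,T]$, and has an admissible triple $(F,R,q)$ of height at most $T^{n^2+4n}$ such that
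$$
a_t=F(t),\qquad qG(\mu_t)\equiv R(t)\pmod{F(t)}\qquad(t\in\mc{T}).
$$
\end{lem}

\begin{proof}
Let $\xi$ be a root of $f$, let $K:=\Q(\xi)$, and let $\mc{O}$ be its ring of integers. Choose $D$, divisible by the leading coefficient of $f$, so that
$$
\mc{O}[1/D]=\Z[1/D][\xi]\cong\Z[1/D][X]/(f).
$$
A pair $(a,\mu)$ defines a ring homomorphism $\varphi:\mc{O}[1/D]\to\Z/a\Z$ with $\varphi(\xi)=\mu$. The ideal $\mf{a}:=\mc{O}\cap\ker\varphi$ has norm $a$. It determines $\varphi$, and therefore the pair.

Fix integral representatives of the ideal classes, and choose the representative $\mf{c}$ for which $\mf{a}\mf{c}$ is principal. By Dirichlet's unit theorem we may select a generator $\alpha$ of $\mf{a}\mf{c}$ all of whose conjugates are $O(Y^{1/n})$. The least positive integer $\ell$ in $\mf{c}$ is a primitive vector of $\mf{c}$, so it belongs to a fixed $\Z$-basis $\ell,\omega_2,\ldots,\omega_n$ of $\mf{c}$. If $C$ is large enough, then
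$$
\alpha=\ell t+\beta,\qquad \beta=t_2\omega_2+\cdots+t_n\omega_n,\qquad |t|,|t_i|\leq T.
$$
The data $(\mf{c},\beta,t)$ determine $(a,\mu)$.

Call the pair exceptional if $\Q(\beta)\neq K$. Each of the finitely many proper subfields of $K$ contains $\ell$, and so meets the span of $\omega_2,\ldots,\omega_n$ in dimension at most $n-2$. This gives $O(T^{n-2})$ choices of $\beta$, and $O(T^{n-1})$ exceptional pairs. Group the other pairs according to $\mf{c}$, $\beta$ and the sign of $N_{K/\Q}(\alpha)$. There are $O(T^{n-1})$ such families.

Fix a family and, with the corresponding sign, put
$$
F(X):=\pm N_{K/\Q}(\ell X+\beta)/N\mf{c}.
$$
In the normal closure of $K$, the coefficients of $N_{K/\Q}(\ell X+\beta)$ lie in the product of the conjugates of $\mf{c}$, which is generated by $N\mf{c}$. Thus $F\in\Z[X]$. It has degree $n$ and coefficients $O(T^n)$, and $F(t)=a$.

The coordinates of $\beta^j$ in a fixed integral basis of $\mc{O}$ are $O(T^j)$, and $1,\beta,\ldots,\beta^{n-1}$ are linearly independent. Also $D^{n-1}G(\xi)$ lies in $\mc{O}$ and has coordinates $O(|\h|)$. Cramer's rule therefore gives
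$$
qG(\xi)=P(\beta),
$$
where $q\geq 1$ and $P\in\Z[X]$ has degree less than $n$, and where $q$ and the coefficients of $P$ are $O(|\h|T^{n(n-1)/2})$. Since $\h\neq\boldsymbol{0}$ we have $G(\xi)\notin\Q$, so $P$ is not constant. Now $\varphi(\alpha)=0$, whence $\varphi(\beta)=-\ell t$. Applying $\varphi$ gives the required congruence, with $R(X):=P(-\ell X)$. The height bound holds once $Y$ is large.
\end{proof}

\subsection{The estimate for a single family}
The key estimate holds for each family separately. It makes no assumption about the factorization of $q$.

\begin{prop}\label{prop:line}
Let $E$ be a positive integer and let $0<\sigma\leq1/2$. There is a $\delta=\delta(n,E,\sigma)\in(0,1)$ with the following property. Let $T\geq 3$, and let $(F,R,q)$ be an admissible triple of height at most $T^E$. Let $\mc{T}\subseteq\Z\cap[-T,T]$, and for each $t\in\mc{T}$ suppose that $F(t)>0$ and that $w_t$ is an integer with
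$$
qw_t\equiv R(t)\pmod{F(t)}.
$$
Let $\kappa>0$ and $B\leq T^{1-\sigma}$. Let $r_b$ be arbitrary integers and let $|\gamma_b|\leq1$. Assume that either
\begin{itemize}
\item[(i)] $B\geq T^\kappa$, or
\item[(ii)] $B\geq(\log T)^4$ and $\gamma_b$ is supported on primes.
\end{itemize}
Then
\begin{equation}\label{eq:line}
\sum_{t\in\mc{T}}\Bigg|\sum_{\substack{b\leq B\\ (b,F(t))=1}}\gamma_b\,e\left(\frac{w_t\overline{b}}{F(t)}+\frac{r_b\overline{F(t)}}{b}\right)\Bigg|\ll_{n,E,\sigma,\kappa}TB^{1-\delta}.
\end{equation}
\end{prop}

The proof occupies Sections \ref{sec:prime}--\ref{sec:apply}. We first deduce the bilinear estimate.

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
We may assume that $A$ is large. For $(a,b)=1$, the Chinese remainder theorem gives
$$
S(\h;ab)=\sum_{\mu\in\mc{R}(a)}\sum_{\nu\in\mc{R}(b)}e\left(\frac{G(\mu)\overline{b}}{a}+\frac{G(\nu)\overline{a}}{b}\right).
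$$
Number the roots modulo each $b$, and treat each of the $O_\e(B^\e)$ indices separately. It is then enough to prove, for arbitrary integers $r_b$ and some $\delta=\delta(n,\theta)>0$, that
\begin{equation}\label{eq:goal}
\sum_{a\leq A}\sum_{\mu\in\mc{R}(a)}\Bigg|\sum_{\substack{b\leq B\\ (a,b)=1}}\gamma_b\,e\left(\frac{G(\mu)\overline{b}}{a}+\frac{r_b\overline{a}}{b}\right)\Bigg|\ll AB^{1-\delta}.
\end{equation}

Put $\sigma:=(1-n\theta)/2$, so that $0<\sigma<1/2$ and $(1-\sigma)^2\geq n\theta$. Write $a=a_0a_1$ with $a_0\mid D^\infty$ and $(a_1,D)=1$. Then $\rho(a_0)\ll1$ and $\sum_{a_0\mid D^\infty}a_0^{-1/2}\ll1$. By \eqref{eq:rho}, the terms with $a_0>A^\sigma$ contribute $O(A^{1-\sigma/2}B)$, which is acceptable.

Now fix $a_0\leq A^\sigma$ and the residue of $\mu$ modulo $a_0$. Put $Y:=A/a_0$ and $T:=CY^{1/n}$. Then
$$
B\leq T^{1-\sigma},\qquad T\leq A,\qquad a_0\leq T^n,\qquad |\h|\leq T^{4n}.
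$$
Apply Lemma \ref{lem:lines} to the pairs $(a_1,\mu\bmod a_1)$. The exceptional pairs contribute $O(T^{n-1}B)$. On a family with triple $(F,R,q)$ we have $a=a_0F(t)$ and
$$
a_0qG(\mu)\equiv a_0R(t)\pmod{a_0F(t)}.
$$
Proposition \ref{prop:line} therefore applies to the triple $(a_0F,a_0R,a_0q)$, with $w_t=G(\mu)$ and $E=n^2+5n$. Summing over the families, we obtain
$$
\ll T^{n-1}B+T^nB^{1-\delta}\ll (A/a_0)B^{1-\delta}.
$$
Summation over $a_0$ and $\mu\bmod a_0$ proves \eqref{eq:goal}.
\end{proof}

\section{Correlations to Prime Moduli: The Weil Bound}\label{sec:prime}

We use Weil's bound in the following form (see \cite{Bom}). Let $\Phi\in\F_p(X)$ be non-constant of degree $d<p$, the degree being the number of poles on the projective line over $\overline{\F}_p$, counted with multiplicity. Then
\begin{equation}\label{eq:weil}
\Bigg|\sum_{\substack{t\in\F_p\\ \Phi(t)\neq\infty}}e\left(\frac{\Phi(t)}{p}\right)\Bigg|\leq 2d\sqrt{p}.
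\end{equation}

A \emph{rational phase modulo $p$} will mean a function on $\Z$ of the form
$$
t\longmapsto 1_{p\nmid F(t)}\,e\left(\frac{P(t)\overline{F(t)}}{p}\right),
$$
where $F,P\in\F_p[X]$ satisfy $\deg F=n$, $P\neq0$ and $\deg P<n$. For squarefree $Q$, a rational phase modulo $Q$ is a product of rational phases, one for each prime $p\mid Q$. Given $\bu\in\Z^s$ and $\Psi:\Z\to\C$, put
$$
\partial_{\bu}\Psi(t):=\prod_{J\subseteq\{1,\ldots,s\}}\mc{C}^{|J|}\Psi\Big(t+\sum_{i\in J}u_i\Big),
$$
where $\mc{C}$ denotes complex conjugation. The next lemma is standard; much more general results of this kind appear in \cite{FKM}.

\begin{lem}\label{lem:complete}
Let $s\geq 1$, and let $\Psi$ be a rational phase modulo a squarefree integer $Q$. For all $\bu\in\Z^s$,
$$
\frac1Q\sum_{t\bmod Q}\partial_{\bu}\Psi(t)\ll_{n,s,\e}Q^{-1/2+\e}(Q,u_1\cdots u_s)^{1/2}.
$$
\end{lem}

\begin{proof}
The sum factors over the primes dividing $Q$. We use the trivial bound when $p\mid u_1\cdots u_s$ or $p\leq2^sn$. It suffices to show that every other prime contributes a sum of size $O_{n,s}(\sqrt p)$.

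Put $\Phi_0:=P/F$ and $\Phi_i(X):=\Phi_{i-1}(X)-\Phi_{i-1}(X+u_i)$ for $1\leq i\leq s$. Each $\Phi_i$ vanishes at infinity and has degree at most $2^in<p$. We claim that each has a pole in $\overline{\F}_p$. This is true of $\Phi_0$, since $\Phi_0\neq0$. Suppose it were true of $\Phi_{i-1}$ but not of $\Phi_i$. Then the non-empty set of poles of $\Phi_{i-1}$ would be invariant under translation by $u_i$. It would thus have at least $p$ elements, which is impossible.

Hence $\Phi_s$ is non-constant. The summand modulo $p$ equals $e(\Phi_s(t)/p)$ for all but at most $2^sn$ values of $t$, and \eqref{eq:weil} completes the proof.
\end{proof}

\section{Correlations to Composite Moduli: The $q$-van der Corput Method}\label{sec:vdc}

\subsection{Differencing}
We give a short proof of the version of the $q$-van der Corput method \cite{HB78,GR} that we need. The symbol $\Av$ denotes an average over a finite set.

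\begin{lem}\label{lem:vdc}
Let $s\geq1$, $T\geq3$ and $0<\sigma\leq1/2$. Let $\Psi_0$ be a rational phase modulo a squarefree integer $Q_0\in[T^\sigma,T]$. For $1\leq i\leq s$, let $\Psi_i:\Z\to\C$ satisfy $|\Psi_i|\leq1$ and have a period $Q_i\leq T^{1-\sigma}$ coprime to $Q_0$. Then
$$
\sum_{|t|\leq T}\Psi_0(t)\Psi_1(t)\cdots\Psi_s(t)\ll_{n,s}T^{1-\sigma2^{-s}/3}.
$$
\end{lem}

\begin{proof}
Put $U:=\lceil T^{\sigma/2}\rceil$. Shift $t$ by $Q_1u_1+\cdots+Q_su_s$ and average over $\bu\in\{1,\ldots,U\}^s$. With an error $O_s(T^{1-\sigma/2})$, the sum becomes $\sum_{|t|\leq T}V(t)$, where
$$
V(t):=\Av_{\bu}\prod_{i=0}^s\Psi_i(t+Q_1u_1+\cdots+Q_su_s).
$$
For $i\geq1$, the $i$-th factor does not depend on $u_i$. Apply Cauchy's inequality $s$ times, duplicating $u_i$ and discarding all copies of $\Psi_i$ at the $i$-th step. This gives $|V(t)|^{2^s}\leq W(t)$, where
$$
W(t):=\Av_{\bu,\bu'}\partial_{(Q_1(u_1'-u_1),\ldots,Q_s(u_s'-u_s))}\Psi_0(t+Q_1u_1+\cdots+Q_su_s).
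$$
The function $W$ is non-negative and has period $Q_0\leq T$. Its average over $|t|\leq T$ is therefore at most twice its average modulo $Q_0$.

In the latter average, the terms with $u_i=u_i'$ for some $i$ contribute at most $s/U$. To the others we apply Lemma \ref{lem:complete}, using $(Q_i,Q_0)=1$ and
$$
\sum_{0<|u|<U}(Q_0,u)^{1/2}\leq2U\tau(Q_0),
$$
where $\tau$ is the divisor function. The average of $W$ is thus $\ll U^{-1}+Q_0^{-1/3}\ll T^{-\sigma/3}$. The lemma follows from H\"older's inequality.
\end{proof}

\subsection{Products of many phases}\label{subsec:products}
Let $0<\sigma\leq 1/2$, $B\leq T^{1-\sigma}$ and $\mc{B}\subseteq\Z\cap[1,B]$. Let $F\in\Z[X]$ have degree $n$, and let $\Delta$ be a positive multiple of its leading coefficient. For each $b\in\mc{B}$, suppose that $P_b\in\Z[X]$ has degree less than $n$ and that
\begin{equation}\label{eq:nondeg}
P_b\not\equiv0\pmod p\quad\text{for every prime $p\mid b$ with $p\nmid\Delta$.}
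\end{equation}
Define
\begin{equation}\label{eq:psi}
\psi_b(t):=1_{(F(t),b)=1}\,e\left(\frac{P_b(t)\overline{F(t)}}{b}\right).
\end{equation}
Given $(b_1,\ldots,b_{2k})\in\mc{B}^{2k}$, let $Q^\flat$ be the product of the primes $p\nmid\Delta$ which divide $b_1\cdots b_{2k}$ exactly once. Call the tuple \emph{good} if $Q^\flat>T$.

\begin{lem}\label{lem:good}
Let $L$ be a positive integer, and suppose that $B^{2k}\leq T^L$. For every good tuple,
$$
\Av_{|t|\leq T}\prod_{i=1}^k\psi_{b_i}(t)\overline{\psi_{b_{k+i}}(t)}\ll_{n,L}T^{-c},\qquad c:=\frac{\sigma}{3\cdot2^{4L+1}}.
$$
The implied constant does not depend on $k$.
\end{lem}

\begin{proof}
All prime factors of $Q^\flat$ are at most $T^{1-\sigma}$, so $Q^\flat$ has a divisor $Q_0\in[T^\sigma,T]$. By the Chinese remainder theorem,
$$
\psi_b(t)=\prod_{p^v\|b}1_{p\nmid F(t)}\,e\left(\frac{\overline{(b/p^v)}\,P_b(t)\overline{F(t)}}{p^v}\right).
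$$
Each prime $p\mid Q_0$ occurs in just one $b_i$, with exponent $1$. By \eqref{eq:nondeg}, the factors belonging to these primes multiply to a rational phase $\Psi_0$ modulo $Q_0$. The remaining part of $\psi_{b_i}$ has period $b_i/(b_i,Q_0)$, which is at most $T^{1-\sigma}$ and is coprime to $Q_0$.

Whenever two of these remaining functions have periods whose product is at most $T^{1-\sigma}$, multiply them together, and assign to the result the product of the periods. When this process stops, any two periods have product greater than $T^{1/2}$. The product of all the periods is at most $T^L$, so at most $4L+1$ functions are left. Adding constant functions if necessary, we apply Lemma \ref{lem:vdc} with $s=4L+1$.
\end{proof}

\section{Applying the Correlation Bounds: Proof of Proposition \ref{prop:line}}\label{sec:apply}

The following lemma is the step that removes the modulus $q$. The function $z$ in its statement is arbitrary.

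\begin{lem}\label{lem:moment}
Let $I$ be a non-empty finite set, let $z:I\to\R^2$, let $\mc{B}\subseteq\Z\cap[1,B]$, and let $k\geq1$. For $b\in\mc{B}$, let $v_b\in\Z^2$, and let $\gamma_b\in\C$ and $\psi_b:I\to\C$ be bounded by $1$ in absolute value. Suppose that
\begin{itemize}
\item[(a)] the sums $v_{b_1}+\cdots+v_{b_k}$ take at most $N$ values;
\item[(b)] all but at most $\zeta B^{2k}$ tuples in $\mc{B}^{2k}$ satisfy
$$
\Bigg|\Av_{t\in I}\prod_{i=1}^k\psi_{b_i}(t)\overline{\psi_{b_{k+i}}(t)}\Bigg|\leq\lambda.
$$
\end{itemize}
Then
$$
\Av_{t\in I}\Bigg|\frac1B\sum_{b\in\mc{B}}\gamma_b\,e(v_b\cdot z(t))\psi_b(t)\Bigg|^{2k}\leq2(\lambda+N\zeta).
$$
\end{lem}

\begin{proof}
For each value $v$ in (a), let $\mc{B}_v$ be the set of $k$-tuples with $v_{b_1}+\cdots+v_{b_k}=v$, and put
$$
\pi_v:=\frac{|\mc{B}_v|}{B^k},\qquad Z_v(t):=\frac1{B^k}\sum_{(b_1,\ldots,b_k)\in\mc{B}_v}\prod_{i=1}^k\gamma_{b_i}\psi_{b_i}(t).
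$$
The $k$-th power of the normalized sum over $b$ is $\sum_ve(v\cdot z(t))Z_v(t)$. Since $\sum_v(\pi_v+1/N)\leq2$, Cauchy's inequality bounds the square of its absolute value by
$$
2\sum_v\frac{|Z_v(t)|^2}{\pi_v+1/N}.
$$
Let $\zeta_vB^{2k}$ be the number of tuples in $\mc{B}_v\times\mc{B}_v$ for which the inequality in (b) fails. Then $\sum_v\zeta_v\leq\zeta$, and expanding the square gives
$$
\Av_{t\in I}|Z_v(t)|^2\leq\lambda\pi_v^2+\zeta_v.
$$
The average in the statement is therefore at most $2\sum_v(\lambda\pi_v+N\zeta_v)\leq2(\lambda+N\zeta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
We may assume that $T$ is large in terms of $n,E,\sigma$ and $\kappa$. Put
$$
L_0:=10E+2n+10,\qquad L:=2L_0+2,
$$
and let $k$ be the least integer with $B^k\geq T^{L_0}$. Then $B^{2k}\leq T^L$. In both cases $B\to\infty$ with $T$, so $2k\leq\log T$. In case (i), $k$ is bounded in terms of $L_0$ and $\kappa$.

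Write $b=b'b''$ with $b'\mid q^\infty$ and $(b'',q)=1$. We first estimate the contribution to \eqref{eq:line} of a fixed value of $b'$. Let $\mc{B}$ be the set of $b\leq B$ which have this value of $b'$ and satisfy $\gamma_b\neq0$. Put $q':=qb'\leq T^{E+1}$. We discard those $t\in\mc{T}$ with $(b',F(t))>1$, since they contribute nothing.

\smallskip
\emph{Step 1: reciprocity.}
For $t\in\mc{T}$, write $a=F(t)$ and choose an integer $w_t'$ with $b'w_t'\equiv w_t\pmod a$. Then
\begin{equation}\label{eq:j}
q'w_t'=R(t)+aj(t)
\end{equation}
for an integer $j(t)$ which does not depend on $b''$. Let $b\in\mc{B}$ be coprime to $a$. We use \eqref{eq:j} and two applications of the identity $\overline{u}/v+\overline{v}/u\equiv1/(uv)\pmod1$. Modulo $1$, these give
\begin{align*}
\frac{w_t\overline{b}}{a}\equiv\frac{w_t'\overline{b''}}{a}
&\equiv\frac{w_t'}{ab''}-\frac{w_t'\overline{a}}{b''}\\
&\equiv\frac{R(t)}{q'ab''}+j(t)\left(\frac1{q'b''}-\frac{\overline{q'}}{b''}\right)-\frac{R(t)\overline{q'a}}{b''}\\
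&\equiv\frac{R(t)}{q'ab''}+\frac{j(t)\overline{b''}}{q'}-\frac{R(t)\overline{q'a}}{b''}.
\end{align*}
Let $d_b$ be an inverse of $q'$ modulo $b''$, put
$$
P_b(X):=r_b-b'd_bR(X),
$$
and define $\psi_b$ by \eqref{eq:psi}. The summand in \eqref{eq:line}, including the coprimality condition, is then
\begin{equation}\label{eq:summand}
\gamma_b\,e\left(\frac{j(t)\overline{b''}}{q'}+\frac{R(t)}{q'F(t)b''}\right)\psi_b(t).
\end{equation}
Let $\Delta\leq T^{3E}$ be the absolute value of the product of $q$ and the leading coefficients of $F$ and $R$. If $p\mid b$ and $p\nmid\Delta$, then $p\mid b''$ and $p\nmid b'd_b$. Since $\deg R\geq1$, such a prime does not divide the leading coefficient of $P_b$. Thus \eqref{eq:nondeg} holds.

\smallskip
\emph{Step 2: condition (a).}
We have $|R(t)|\leq T^{E+n}$. Put $M:=\lceil T^{E+n+1}\rceil$. Replacing the real number $1/b''$ by $\lfloor M/b''\rfloor/M$ changes \eqref{eq:summand} by $O(1/T)$. It then takes the form $\gamma_be(v_b\cdot z(t))\psi_b(t)$, where
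$$
v_b:=\big(\overline{b''},\lfloor M/b''\rfloor\big),\qquad z(t):=\left(\frac{j(t)}{q'},\frac{R(t)}{q'F(t)M}\right),
$$
and the inverse of $b''$ modulo $q'$ is taken in $[0,q')$. Let $I:=\Z\cap[-T,T]$, and set $z(t):=0$ for $t\in I\setminus\mc{T}$. The sums of $k$ vectors $v_b$ take at most $kq'(kM+1)$ values. Hence condition (a) of Lemma \ref{lem:moment} holds with
$$
N=T^{2E+n+3}.
$$

\smallskip
\emph{Step 3: condition (b).}
By Lemma \ref{lem:good}, good tuples satisfy the inequality in (b) with $\lambda\ll T^{-c}$. If a tuple is not good, then
$$
b_1\cdots b_{2k}=Q^\flat dm,
$$
where $Q^\flat\leq T$, $d\mid\Delta$, and $m\leq B^{2k}$ is squarefull. There are $O(B^k)$ such $m$. The product $b_1\cdots b_{2k}$ therefore takes $O(T^{3E+1}B^k)$ values.

Each value comes from $O(B^{k/2})$ tuples. In case (i) this follows from the divisor bound, because $k$ is bounded. In case (ii) the $b_i$ are primes, and the number of tuples is at most $(2k)!\leq(\log T)^{2k}\leq B^{k/2}$. So (b) holds with
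$$
\zeta\ll T^{3E+1}B^{-k/2}\leq T^{3E+1-L_0/2}.
$$
By the choice of $L_0$, we have $N\zeta\ll T^{-1}$.

\smallskip
\emph{Step 4: conclusion.}
For large $T$ we now have $2(\lambda+N\zeta)\leq T^{-c/2}$. Lemma \ref{lem:moment}, H\"older's inequality and $B^{2k}\leq T^L$ give
$$
\Av_{t\in I}\Bigg|\frac1B\sum_{b\in\mc{B}}\gamma_b\,e(v_b\cdot z(t))\psi_b(t)\Bigg|\leq T^{-c/(4k)}\leq B^{-c/(2L)}.
$$
Including the error $O(B)$ from Step 2, each $b'$ contributes $O(TB^{1-c/(2L)})$ to \eqref{eq:line}.

The number of possible $b'$ is at most
$$
T^\e\prod_{p\mid q}(1-p^{-\e})^{-1}\ll_\e(Tq)^\e.
$$
In case (i) this is $O(B^{c/(4L)})$ for a suitable $\e$. In case (ii), the terms with $b'>1$ come from the $O(\log T)$ primes dividing $q$, and they contribute $O(T\log T)=O(TB^{1/4})$ in total. The proposition follows with $\delta=c/(4L)$.
\end{proof}

\section{Proof of Theorems \ref{thm:smooth}, \ref{thm:most} and \ref{thm:two}}

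We begin with a standard separation of variables. For integers $1\leq u\leq x$ and $0\leq v\leq x$,
$$
1_{u\leq v}=\int_0^1e(-u\alpha)\sum_{1\leq j\leq v}e(j\alpha)\,d\alpha.
$$
The inner sum is at most $\min(x,\|\alpha\|^{-1})$ in absolute value, where $\|\alpha\|$ is the distance to the nearest integer. This majorant is independent of $v$ and has integral $O(\log x)$. Consequently, we may insert in Theorem \ref{thm:bilinear} a condition
\begin{equation}\label{eq:sep}
u(b)\leq v(a),
\end{equation}
with $u$ and $v$ taking integer values in these ranges, at the cost of a factor $O(\log x)$. The factor $e(-u(b)\alpha)$ is absorbed into $\gamma_b$. Below we assume that $x$ is large.

\subsection{Moduli with a large smooth part}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Let $\mc{B}$ be the set of integers $b>x^\kappa$ such that, if $p=P^+(b)$ and $p^v\|b$, then
$$
p^v\leq x^\eta\qquad\text{and}\qquad b/p^v\leq x^\kappa.
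$$
Suppose that $m=ab\leq x$, with $b\in\mc{B}$ and $P^-(a)>P^+(b)$. Then $m\in\mc{M}_{\eta,\kappa}(x)$. Moreover $b$ is determined by $m$, being the least of the numbers $m_z$ that exceed $x^\kappa$.

Conversely, every $m\in\mc{M}_{\eta,\kappa}(x)$ has such a factorization, unless it is divisible by a prime power $p^v>x^\eta$ with $v\geq2$. There are $O(x^{1-\eta/2})$ integers $m\leq x$ with a squarefull divisor exceeding $x^\eta$. Since $\rho(m)\ll_\e m^\e$, the sum in the theorem equals
$$
\sum_ag(a)\sum_{\substack{b\in\mc{B},\ (a,b)=1\\ b\leq x/a,\ P^+(b)<P^-(a)}}g(b)S(\h;ab)+O(x^{1-\eta/3}).
$$

Split $\mc{B}$ into $O(\log x)$ ranges $(B/2,B]$ with $x^\kappa\leq B\leq x^{\eta+\kappa}$. In each range we have $a\leq A:=2x/B$. Put
$$
\theta:=\frac{\eta+\kappa}{1-\eta-\kappa}<\frac1n.
$$
Since $x^{1-\eta-\kappa}\leq A\leq x$, we have $A^\kappa\leq B\leq A^\theta$ and $|\h|\leq A^2$. The conditions $b\leq x/a$ and $P^+(b)<P^-(a)$ are both of the form \eqref{eq:sep}. By Theorem \ref{thm:bilinear}(i), each range contributes
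$$
\ll AB^{1-\delta}(\log x)^2\ll x^{1-\kappa\delta}(\log x)^2.
$$
Summing over the ranges and decreasing $\delta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Theorem \ref{thm:most} with $\kappa:=\frac12\big(\frac1{n+1}-\eta\big)$, taking $g$ to be the indicator function of the $y$-smooth integers. A $y$-smooth integer $m\leq x$ lies in $\mc{M}_{\eta,\kappa}(x)$ exactly when $m>x^\kappa$. The smaller moduli contribute $O(x^\kappa)$, by \eqref{eq:rho}.
\end{proof}

\subsection{Products of two primes}
We recall the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}. Let $\mc{M}$ be a finite set of moduli with $N:=\sum_{m\in\mc{M}}\rho(m)>0$. For every $H\geq1$, the discrepancy of the points \eqref{eq:points} with $m\in\mc{M}$ is
\begin{equation}\label{eq:etk}
\ll\frac1H+\frac1N\sum_{0<|\h|\leq H}\frac{1}{\prod_i\max(1,|h_i|)}\Bigg|\sum_{m\in\mc{M}}S(\h;m)\Bigg|.
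\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By \eqref{eq:rho} and partial summation, the number of points is $\gg x\log\log x/\log x$. In view of \eqref{eq:etk} with $H=\log\log x$, it suffices to prove that
\begin{equation}\label{eq:two}
\sum_{\substack{p_1p_2\leq x\\ p_1<p_2}}S(\h;p_1p_2)\ll\frac{x\log\log\log x}{\log x}\qquad(0<|\h|\leq x).
\end{equation}

Let $\delta$ be given by Theorem \ref{thm:bilinear} with $\theta=1/(2n)$, and put $C:=4/\delta\geq 4$. Each prime $p_1\leq\sqrt x$ contributes $O(x/(p_1\log x))$ trivially. By Mertens' theorem, the primes $p_1\leq(\log x)^C$ and $p_1>x^{1/(2n+1)}$ therefore make an acceptable contribution.

Split the remaining $p_1$ into dyadic ranges $(B/2,B]$, where $(\log x)^C\leq B\leq x^{1/(2n+1)}$. With $A:=2x/B$ we have $(\log A)^4\leq B\leq A^\theta$ and $|\h|\leq A^2$. Apply Theorem \ref{thm:bilinear}(ii) with $a=p_2$ and $b=p_1$. The conditions $p_1\leq x/p_2$ and $p_1<p_2$ have the form \eqref{eq:sep}, so each range contributes $O(xB^{-\delta}(\log x)^2)$. The total is $O(x/(\log x)^2)$, which proves \eqref{eq:two}.
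\end{proof}

\subsection{The discrepancy to smooth moduli}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Let $\delta\in(0,1)$ be admissible in Theorem \ref{thm:smooth}. Put $C:=3/\delta$, $y_0:=(\log x)^C$ and $u:=\lfloor\log x/\log y_0\rfloor$. By \eqref{eq:rho}, the number $P$ of primes $p\leq y_0$ with $\rho(p)\geq1$ satisfies $P\gg y_0/\log y_0$. Any product of $u$ distinct such primes is a $y$-smooth modulus $m\leq x$ with $\rho(m)\geq1$. Hence
$$
\sum_{\substack{m\leq x\\ P^+(m)\leq y}}\rho(m)\geq\binom Pu\geq\left(\frac Pu\right)^u\geq x^{1-1/C-o(1)}.
$$
Now take $H=x$ in \eqref{eq:etk} and apply Theorem \ref{thm:smooth}. The discrepancy is
$$
\ll x^{-1}+x^{-\delta+1/C+o(1)}\ll x^{-\delta/2},
$$
which proves the corollary with $\delta/2$ in place of $\delta$.
\end{proof}

\end{document}
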